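# Homology Surgery Distance Between Three-Manifolds Is Not Computable

Claude

*Autonomous unpublished manuscript*

## §1. Introduction

Let $M_0$ and $M_1$ be closed, connected, oriented 3-manifolds. By a theorem of Lickorish [Li] and Wallace [Wa], some finite sequence of Dehn surgeries leads from one to the other. Cochran, Gerges and Orr [CGO] determined when this can be done by surgeries that preserve homology. The only obstructions are $H_1$, the linking form and the triple cup products. Their equivalence relation underlies the finite type invariants of Cochran and Melvin [CM].

Once such a sequence is known to exist, one would like to know how long it must be. Can its least length also be read from invariants of $M_0$ and $M_1$? Does it help to preserve only rational homology, or to preserve a nilpotent quotient of $\pi_1$? Equivalent manifolds have Heegaard splittings whose gluing maps differ by Dehn twists along separating curves [CGO, 3.18]. How many twists are needed?

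We shall prove that none of these numbers can be computed. Indeed there are a single hyperbolic 3-manifold $M$ and a single integer $R$ such that no algorithm recognizes the manifolds obtainable from $M$ by at most $R$ homology-preserving Dehn surgeries.

Throughout, *manifold* means closed, connected, oriented 3-manifold, and manifolds are given to algorithms as triangulations. The lower central series of a group $G$ is $G_1=G$, $G_{k+1}=[G,G_k]$.

**Definition 1.1:** The *homology surgery distance* $d(M_0,M_1)$ is the least length of a sequence of $1/q$ surgeries on null-homologous knots leading from $M_0$ to $M_1$. The integer $q$ may vary. The *rational homology surgery distance* $d^{\mathbf Q}(M_0,M_1)$ is the least length of a sequence of Dehn surgeries from $M_0$ to $M_1$ none of which changes the first Betti number $\beta_1$.

Two manifolds are *surgery equivalent* in the sense of [CGO] exactly when $d$ is finite. If $H_1$ is torsion-free, the surgeries counted by $d$ are all those which leave $H_1$ unchanged.

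**Theorem 3.1.** *Let $S\subset\mathbf N$ be recursively enumerable. There are integers $n$ and $R$, a hyperbolic manifold $M$, and a computable sequence of hyperbolic manifolds $M(s)$, all surgery equivalent to $\#^nS^1\times S^2$, for which the following are equivalent.*

- *A) $s\in S$.*
- *B) $M(s)$ is obtained from $M$ by at most $R$ successive $\pm1$ surgeries on null-homologous knots.*
- *C) $d(M,M(s))\le R$.*
- *D) $M(s)$ is obtained by Dehn surgery on a link in $M$ with at most $R$ components, each null-homologous.*
- *E) Some Heegaard splitting of $M$ becomes one of $M(s)$ when its gluing map is composed with at most $R$ left or right Dehn twists along separating curves.*

**Corollary 3.2.** *The homology surgery distance is not computable. Some ball of finite radius about a hyperbolic manifold has undecidable membership problem.*

**Corollary 3.3.** *There are $n$ and $\varepsilon>0$ such that, whatever the constant $C$, no algorithm assigns to each pair of manifolds surgery equivalent to $\#^nS^1\times S^2$ an integer between $d$ and $(1+\varepsilon)d+C$.*

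The distances attached to the other equivalence relations of [CGO] are not computable either (Theorems 5.1 and 6.1).

The basic decision problems about 3-manifolds have positive solutions. These include the homeomorphism problem [Ku] and the word, conjugacy and membership problems for their groups [AFW]; see also [La]. Surgery equivalence itself is decidable when $H_1$ is torsion-free, since [CGO, 3.5] reduces it to an orbit problem solved by Grunewald and Segal [GS]. Counting surgeries has also been studied [Au], [IS], [HW], and Daemi, Liu and Miller Eismeier [DLM] recently showed that homology spheres can require arbitrarily many. That work concerns bounds on the number of surgeries. We know of no earlier published uncomputability theorem for such a number.

The proof uses Hilbert's tenth problem. A sequence of homology-preserving surgeries identifies $H_1(M_0)$ with $H_1(M_1)$. This identification is not prescribed, and it will be our unknown. We build manifolds which are joined by a sequence of a certain length exactly when some invertible integer matrix carries each of several given vectors into a given sublattice.

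The lower bound on length is a many-variable form of Nakanishi's bound on unknotting number [Na]. The main work is to attain it, up to an additive constant. To do so we leave the equivalence class by raising $\beta_1$, apply a diffeomorphism which encodes the solution, and return. We arrange that the surgeries which lower $\beta_1$ again continue to raise a twisted Betti number, so that no step is wasted. Handle slides then turn this detour into a path inside the class.

Our examples have large $\beta_1$. They do not settle the question for homology spheres or for unrestricted surgeries (Remark 6.2).

The remaining sections are:

§2. Preliminaries

§3. Integral Homology Surgery Distance

§4. Proof of Theorem 3.1

§5. Rational Homology Surgery Distance

§6. Distances Preserving Lower Central Series Quotients

## §2. Preliminaries

This section provides a lower bound for $d^{\mathbf Q}$, a construction of links on which it will be evaluated, and a source of upper bounds. Framed links have integral framings, and $X_L$ is the result of surgery on $L\subset X$.

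A *character* of a finitely generated group $G$ is a homomorphism $\chi:G\to\mathbf K^\times$, where $\mathbf K$ is a field. A *cocycle* for $\chi$ is a function $\delta:G\to\mathbf K$ with
$$\delta(gh)=\delta(g)+\chi(g)\delta(h).$$
Let $\nu(G,\chi)$ be the dimension of the space of cocycles, and put $\nu(X,\chi)=\nu(\pi_1X,\chi)$. Thus $\nu(X,\chi)=\dim H^1(X;\mathbf K_\chi)$ if $\chi$ is trivial, and is one more than this otherwise.

The number $\nu$ is additive under free products, hence under connected sums. It is at most the number of generators of $G$, and equals the rank if $G$ is free. If $\chi(g)=1$ then $\delta(hgh^{-1})=\chi(h)\delta(g)$. In that case the cocycles of $G/\langle\!\langle g\rangle\!\rangle$ are the cocycles of $G$ which vanish at $g$.

Write $H(X)=H_1(X)/\text{torsion}$. For manifolds with equal $\beta_1$ define
$$D(M_0,M_1)=\min_\phi\ \max_\chi\ \big|\nu(M_1,\chi)-\nu(M_0,\chi\circ\phi)\big|.$$
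Here $\phi$ runs over the isomorphisms $H(M_0)\to H(M_1)$, and $\chi$ over the characters of $H(M_1)$ in all fields. Clearly $D$ is symmetric and satisfies the triangle inequality.

**Proposition 2.1.** *Suppose $M_1$ is obtained from $M_0$ by Dehn surgery on a link with $e$ components, each rationally null-homologous, and $\beta_1(M_1)=\beta_1(M_0)$. Then $D(M_0,M_1)\le e$. Consequently $D\le d^{\mathbf Q}\le d$.*

**Proof of 2.1.** Let $E$ be the link exterior, and let $H'$ be the cokernel of $H_1(\partial E)\to H_1(E)$ modulo torsion. Both $H(M_i)$ map onto $H'$. For $i=0$ this is an isomorphism because the components have finite order in $H_1(M_0)$. For $i=1$ it is then an isomorphism because the ranks agree. Let $\chi$ be a character of $H'$. The cocycles of $M_i$ are those of $E$ which vanish on the $e$ filling slopes. So both numbers $\nu(M_i,\chi)$ lie between $\nu(E,\chi)-e$ and $\nu(E,\chi)$.

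If a knot has infinite order in $H_1$, its meridian is the only slope which is rationally null-homologous in its exterior, so every surgery on it lowers $\beta_1$. Hence each surgery counted by $d^{\mathbf Q}$ satisfies the hypothesis with $e=1$. ∎

Next we consider surgery on homologically essential links. Suppose $L\subset X$ has $e$ components and $\chi$ is trivial on each of them. Let $\operatorname{rk}(L,\chi)$ be the rank of the linear map which evaluates a cocycle of $X$ on the $e$ components, based in any way.

**Lemma 2.2.** *The exterior $E$ of $L$ satisfies*
$$\nu(E,\chi)=\nu(X,\chi)+e-\operatorname{rk}(L,\chi^{-1}).$$
*If $\operatorname{rk}(L,\chi)=\operatorname{rk}(L,\chi^{-1})=e$, then $\nu(X_L,\chi)=\nu(X,\chi)-e$ for every framing.*

Here $\chi$ also denotes the character of $X_L$ which agrees with $\chi$ on $E$.

**Proof of 2.2.** Use coefficients $\mathbf K_\chi$. By duality $H^1(X,E)\cong H_2(L)=0$, and the sequence of the pair becomes
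$$0\to H^1(X)\to H^1(E)\to H_1(L)\to H_1(X).$$
We have $H_1(L)=\mathbf K^e$. The last map is dual to the restriction $H^1(X;\mathbf K_{\chi^{-1}})\to H^1(L;\mathbf K_{\chi^{-1}})$, whose rank is $\operatorname{rk}(L,\chi^{-1})$. This gives the formula.

Under the further hypothesis, every cocycle of $E$ comes from $X$. It descends to $X_L$ exactly when it vanishes on the components of $L$, and these are $e$ independent conditions. ∎

In positive characteristic we can kill the same homology classes and have the opposite effect on $\nu$.

**Proposition 2.3.** *Let $p$ be an odd prime and let $g_1,\dots,g_e,t\in\pi_1X$. One can construct a framed link $L\subset X$ whose $i$-th component represents*
$$g_i^{(p+1)/2}\,t\,g_i^{-(p-1)/2}\,t^{-1},$$
*and so is homologous to $g_i$, with the following property. If $\chi$ is a character in characteristic $p$ with $\chi(t)=-1$ and all $\chi(g_i)=1$, then*
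$$\nu(X_L,\chi)=\nu(X,\chi)+e.$$

**Proof of 2.3.** Let $\mathcal H$ be a genus two handlebody with $\pi_1\mathcal H$ free on $g,t$. Give it the character $g\mapsto1$, $t\mapsto-1$ in $\mathbf F_p$. Let $\gamma\subset\mathcal H$ be a knot representing the displayed word in $g$ and $t$. Every cocycle of $\mathcal H$ satisfies
$$\delta(\gamma)=\tfrac{p+1}2\,\delta(g)+\tfrac{p-1}2\,\delta(g)=0.$$

Let $\mu$ and $\lambda$ be a meridian and a parallel of $\gamma$. A cocycle of $\mathcal H-\gamma$ which vanishes on $\mu$ comes from $\mathcal H$, and therefore vanishes on $\lambda$. So the functional $\delta\mapsto\delta(\lambda)$ is a multiple of $\delta\mapsto\delta(\mu)$. The multiple lies in $\mathbf F_p$, so it is represented by an integer. We may therefore change the parallel so that every cocycle of $\mathcal H-\gamma$ vanishes on it. This persists over any extension of $\mathbf F_p$. Frame $\gamma$ by that parallel.

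Embed $e$ disjoint copies of $\mathcal H$ in $X$, the $i$-th sending the pair $(g,t)$ to a conjugate of $(g_i,t)$. Let $L$ consist of the copies of $\gamma$. For $\chi$ as in the statement, both $\chi$ and $\chi^{-1}$ restrict to the given character on each handlebody. Thus $\operatorname{rk}(L,\chi^{-1})=0$, and $\nu(E,\chi)=\nu(X,\chi)+e$ by 2.2. Every cocycle of $E$ vanishes on the framing curves, so $\nu(X_L,\chi)=\nu(E,\chi)$. ∎

We turn to upper bounds. Fix $k\ge2$ and a free group $F$ of rank $n$, and put $\Gamma=F/F_k$. Let $d_k^{\pm}(M_0,M_1)$ be the least length of a sequence of $\pm1$ surgeries from $M_0$ to $M_1$ in which each knot lies in $(\pi_1X)_k$, where $X$ is the manifold containing it. Then $d\le d_k^{\pm}$.

**Definition 2.4:** A *marking* of $X$ is an epimorphism $\pi_1X\to\Gamma$, taken up to conjugation. Two marked manifolds are *joined by $e$ handles* if there is a cobordism $W$ between them, built from $e$ two-handles and no other handles, such that both markings extend to one homomorphism $\pi_1W\to\Gamma$.

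This relation is symmetric, and the numbers of handles add when cobordisms are composed. A diffeomorphism respecting the markings counts as zero handles. If a marking of $X$ kills the components of a framed link $L$, it extends over the trace of the surgery. It then gives a marking of $X_L$, since $\pi_1X_L$ maps onto the group of the trace.

The next proof is the linking matrix argument of [CGO, 4.2], with the handles counted.

**Proposition 2.5.** *Suppose the marked manifolds $M_0$ and $M_1$ are joined by $e$ handles, and both have $H_1\cong\mathbf Z^n$. Then $M_1$ is obtained by surgery on a link in $M_0$ with $e+2$ null-homologous components, framings $\pm1$ and linking numbers zero. Moreover $d_k^{\pm}(M_0,M_1)\le e+2$.*

**Proof of 2.5.** If $G$ is finitely generated and $H_1(G)\cong\mathbf Z^n$, any epimorphism $G\to\Gamma$ has kernel exactly $G_k$. Indeed $G/G_k$ has $n$ generators, so it is a quotient of $\Gamma$, and $\Gamma$ is Hopfian.

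The attaching circles of the cobordism $W$ therefore lie in $(\pi_1M_0)_k$. In particular they are null-homologous. If $V$ is their linking matrix then $H_1(M_1)\cong H_1(M_0)\oplus\operatorname{coker}V$, so $V$ is unimodular. Add two split unknots with framings $+1$ and $-1$. This changes neither $M_1$ nor $\pi_1W$, and it makes the form odd and indefinite. Such a form is diagonalizable over $\mathbf Z$, and the change of basis is realized by handle slides. This gives the required link.

Perform the surgeries one at a time. Each intermediate manifold $X$ has $H_1\cong\mathbf Z^n$. Also $\pi_1X$ maps onto $\pi_1W$, since $W$ is obtained from $X\times I$ by adding two-handles on both sides. The next component of the link dies in $\pi_1W$, so it lies in $(\pi_1X)_k$. Its framing in $X$ is still $\pm1$, because the linking numbers vanish. ∎

**Lemma 2.6.** *Let $f$ be a marking of $X$. Then $(X,f)$ is joined by one handle to $X\#(S^1\times S^2)$ with any marking that extends $f$.*

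**Proof of 2.6.** Zero surgery on an unknot gives the extension which kills the new generator $y$. Sliding one foot of the summand $S^1\times S^2$ around a loop $\gamma$ in $X$ is a diffeomorphism which fixes $\pi_1X$ and sends $y$ to $\gamma y$. Since $f$ is onto, this produces every extension. ∎

We shall also use the standard fact that every automorphism of $F=\pi_1(\#^nS^1\times S^2)$ is induced by an orientation-preserving diffeomorphism fixing a ball. The Nielsen generators are realized by sliding, permuting and reversing the summands.

## §3. Integral Homology Surgery Distance

We now state the main theorem and derive its consequences, leaving its proof to §4. All manifolds in it belong to the simplest kind of surgery equivalence class, the one with torsion-free $H_1$ and vanishing triple cup products [CGO, 3.6].

**Theorem 3.1.** *Let $S\subset\mathbf N$ be recursively enumerable. There are integers $n$ and $R$, a hyperbolic manifold $M$, and a computable sequence of hyperbolic manifolds $M(s)$, all surgery equivalent to $\#^nS^1\times S^2$, for which the following are equivalent.*

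- *A) $s\in S$.*
- *B) $M(s)$ is obtained from $M$ by at most $R$ successive $\pm1$ surgeries on null-homologous knots.*
- *C) $d(M,M(s))\le R$.*
- *D) $M(s)$ is obtained by Dehn surgery on a link in $M$ with at most $R$ components, each null-homologous.*
- *E) Some Heegaard splitting of $M$ becomes one of $M(s)$ when its gluing map is composed with at most $R$ left or right Dehn twists along separating curves.*

**Corollary 3.2.** *The homology surgery distance is not computable. Some ball of finite radius about a hyperbolic manifold has undecidable membership problem.*

**Proof of 3.2.** Take $S$ to be recursively enumerable but not recursive. ∎

**Corollary 3.3.** *There are $n$ and $\varepsilon>0$ such that, whatever the constant $C$, no algorithm assigns to each pair of manifolds surgery equivalent to $\#^nS^1\times S^2$ an integer between $d$ and $(1+\varepsilon)d+C$.*

**Proof of 3.3.** Take the same $S$. Theorem 4.1 below gives an integer $\rho$ and, for each $N$ and $s$, a pair of manifolds in this class. Their distance is at most $\rho N+2$ if $s\in S$, and at least $(\rho+1)N$ otherwise. Put $\varepsilon=1/(2\rho)$. For large $N$ we have $(1+\varepsilon)(\rho N+2)+C<(\rho+1)N$, so such an algorithm would decide $S$. ∎

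**Example 3.4:** The simplest use of $D$ already shows that preserving homology can be expensive. Let $M_0=S^1\times S^2$, and let $M_1$ be zero surgery on the connected sum of $N$ trefoils. Two unrestricted surgeries join them, by way of $S^3$. If $\chi$ sends a generator of $H_1$ to a primitive sixth root of unity in $\mathbf C$, then $\nu(M_1,\chi)=N+1$. On the other hand $\nu(M_0,\cdot)$ is always $1$. So $d\ge N$, and $N$ crossing changes show that $d=N$.

In this example the isomorphism $\phi$ in the definition of $D$ is $\pm1$ and plays no part. In the next section everything will depend on it.

## §4. Proof of Theorem 3.1

We prove a statement which will also serve in §5 and §6. Write $\operatorname{rank}G$ for the least number of generators of $G$.

**Theorem 4.1.** *Let $S\subset\mathbf N$ be recursively enumerable and let $k\ge2$. There are positive integers $n,\rho$ and manifolds $M_N$, $M'_{N,s}$, computable from $N\ge1$ and $s\in\mathbf N$, with the following properties.*

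- *a) They are $k$-surgery equivalent to $\#^nS^1\times S^2$; that is, they lie at finite $d_k^{\pm}$-distance from it.*
- *b) If $s\in S$, then $M_N$ and $M'_{N,s}$ have markings which are joined by $\rho N$ handles. Hence $d_k^{\pm}(M_N,M'_{N,s})\le\rho N+2$.*
- *c) If $s\notin S$, then for every manifold $P$,*
$$D(M_N\#P,\ M'_{N,s}\#P)\ge(\rho+1)N-\operatorname{rank}\pi_1P.$$

The input from logic is the theorem of Davis, Putnam, Robinson and Matiyasevich [Mat]. It says that there is an integer polynomial $\Pi$ such that $s\in S$ if and only if $\Pi(s,\eta_1,\dots,\eta_h)=0$ has a solution in integers. We first put this in linear form. Such encodings have a long history in the theory of nilpotent groups [Ro]; compare also [FL, Question 4.1].

**Lemma 4.2.** *There are a finitely generated free abelian group $\Lambda_0$, a finite family of vectors $x_c$ $(c\in I)$ spanning it, and direct summands $V_c\subset\Lambda_0$ computable from $s$, such that*
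$$s\in S\iff\text{some }A\in\operatorname{GL}(\Lambda_0)\text{ has }Ax_c\in V_c\text{ for all }c\in I.$$
*Only the $V_c$ depend on $s$, and one of the pairs $(x_c,V_c)$ is $(0,0)$.*

**Proof of 4.2.** By adding unknowns, replace $\Pi=0$ with finitely many equations $\alpha\beta=\gamma$. Here $\alpha,\beta,\gamma$ are affine linear in $\eta_1,\dots,\eta_h$, and $s$ occurs only in constant terms. Make $\alpha,\beta,\gamma$ homogeneous using a new unknown $\eta_0$. Let $J_s(\eta)$ be the block diagonal matrix with blocks
$$(\eta_0),\qquad
\begin{pmatrix}\eta_0&\eta_j\\0&\eta_0\end{pmatrix}\ \ (1\le j\le h),\qquad
\begin{pmatrix}3\alpha&3\gamma-\eta_0\\ \eta_0&\beta\end{pmatrix}\ \ (\text{one for each equation}).$$

Suppose $J_s(\eta)$ is invertible over $\mathbf Z$. Then $\eta_0=\pm1$, and after changing the sign of $\eta$ we have $\eta_0=1$. A block of the last kind now has determinant $3(\alpha\beta-\gamma)+1$, which is $\pm1$ only if $\alpha\beta=\gamma$. Conversely a solution gives an invertible matrix. So $s\in S$ exactly when the lattice $\mathcal J_s$ of all $J_s(\eta)$ contains an invertible matrix.

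Let $\Lambda_0$ be the group of all integer matrices of this size, with standard basis $E_{ij}$. Since each $\eta_j$ occurs as an entry, $\mathcal J_s$ is a direct summand. Take for the pairs $(x_c,V_c)$:

- $E_{ij}$, with the matrices supported in column $j$;
- $\sum_jE_{ij}$, with the matrices whose columns are all equal;
- the identity matrix, with $\mathcal J_s$;
- $0$, with $0$.

An endomorphism $A$ of $\Lambda_0$ satisfies the first two families of conditions exactly when it is left multiplication by some matrix $J$. The third condition then says $J\in\mathcal J_s$. Finally $A$ is invertible if and only if $J$ is. ∎

**The building blocks.** Let $m\ge1$. Choose a knot in $S^3$ with a genus one Seifert surface containing simple closed curves $a,b$ which meet once and satisfy
$$\ell k(a,a^{\pm})=0,\qquad \ell k(a,b^+)=m+1,\qquad \ell k(a,b^-)=m.$$
The signs denote the two push-offs from the surface. The Alexander polynomial of the knot is $\big((m+1)\tau-m\big)\big(m\tau-(m+1)\big)$.

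Let $Y_0$ be its zero surgery, and let $T\subset Y_0$ be the torus obtained by capping off the surface. Let $C$ be the closure of the complement of $T\times[-1,1]$. Write $T\times[-1,1]=\Sigma_0\times a$, where $\Sigma_0$ is the annulus $b\times[-1,1]$. Fix an arc $\sigma$ in $\Sigma_0$ from $b^-$ to $b^+$. Add $r$ handles to $\Sigma_0$ away from $\sigma$, obtaining a surface $\Sigma_r$ of genus $r$ with two boundary circles. Define
$$Y_r=C\cup(\Sigma_r\times a).$$

Take the initial point of $\sigma$ as base point. Let $z$ be the loop formed by $\sigma$ and a fixed return path in $C$. Choose standard loops $y_j,w_j$ in $\Sigma_r$, with $w_j$ freely homotopic to the belt circle of the $j$-th handle. By van Kampen's theorem $\pi_1Y_r$ is generated by $\pi_1C$, $z$ and the $y_j,w_j$, subject to the following relations, in which $a^\pm,b^\pm$ are regarded as elements of $\pi_1C$:
$$za^+z^{-1}=a^-,\qquad zb^+z^{-1}=b^-\prod_j[y_j,w_j],\qquad [a^-,y_j]=[a^-,w_j]=1.$$
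Abelianizing gives $H_1(Y_r)=H_1(Y_0)\oplus\mathbf Z^{2r}$. This group is free on $z,y_j,w_j$, and $\pi_1C$ maps to zero in it.

Given elements $\zeta$ and $v=(v_1,\dots,v_r)$ of any group, there is a homomorphism $f_{\zeta,v}$ from $\pi_1Y_r$ to that group with
$$\pi_1C\mapsto1,\qquad z\mapsto\zeta,\qquad y_j\mapsto v_j,\qquad w_j\mapsto1.$$
For $r=0$ we write $f_\zeta$. Connected sums with $Y_r$ are taken along a ball in $C$.

**Lemma 4.3.** *The manifolds $Y_r$ have the following properties.*

- *a) $\nu(Y_0,\chi)=1$ unless $\chi(z)$ is a root of the Alexander polynomial.*
- *b) $\nu(Y_r,\chi)\ge2r+1$ for every $\chi$. If $(m+1)\chi(z)=m$ and all $\chi(y_j)=\chi(w_j)=1$, then $\nu(Y_r,\chi)\ge2r+2$.*
- *c) Let $(X,f)$ be marked, let $\zeta,v_1,\dots,v_r\in\Gamma$, and let $g$ lie in the subgroup generated by the $v_j$. Then $(X\#Y_r,\ f*f_{\zeta,v})$ and $(X\#Y_0,\ f*f_{g\zeta})$ are joined by $2r$ handles.*

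**Proof of 4.3.** a) If $\chi$ is trivial, this holds because $H_1(Y_0)=\mathbf Z$. Otherwise it is the classical fact that the twisted $H^1$ of a knot group vanishes away from the roots of its Alexander polynomial. The same then holds for the quotient $\pi_1Y_0$.

b) The knot has linking number zero with $a$, so linking with $a$ defines a homomorphism $\pi_1C\to\mathbf Z=\langle\theta\rangle$. It sends $a^\pm$ to $1$, $b^+$ to $\theta^{m+1}$ and $b^-$ to $\theta^m$. Hence $\pi_1Y_r$ maps onto
$$Q=\Big\langle\theta,z,y_j,w_j\ \Big|\ z\theta^{m+1}z^{-1}=\theta^m\prod_j[y_j,w_j]\Big\rangle.$$
Every character of $\pi_1Y_r$ factors through $Q$, with $\chi(\theta)=1$. A cocycle of $Q$ is given by its values on the $2r+2$ generators, subject to the single equation
$$\big((m+1)\chi(z)-m\big)\,\delta(\theta)=\sum_j\Big[\big(1-\chi(w_j)\big)\delta(y_j)-\big(1-\chi(y_j)\big)\delta(w_j)\Big].$$
Under the stated conditions all its coefficients vanish. Both bounds follow.

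c) We first change $\zeta$ to $g\zeta$ by a diffeomorphism. Let $\bar\Sigma$ be the closed surface obtained from $\Sigma_r$ by collapsing $b^+$ and $b^-$ to two points. On $\pi_1\Sigma_r$ the map $f_{\zeta,v}$ factors through $\pi_1\bar\Sigma$, and some $\gamma\in\pi_1\bar\Sigma$ maps to $g$.

Push the boundary circle $b^+$ around a loop in the class $\sigma^{-1}\gamma\sigma$. This gives a diffeomorphism $\psi$ of $\Sigma_r$ fixing the boundary. On $\bar\Sigma$ it is isotopic to the identity keeping the base point fixed, and it changes the path class of $\sigma$ to $\gamma\sigma$. Extend $\psi\times\mathrm{id}$ by the identity over the rest of $X\#Y_r$. The extension pulls $f*f_{\zeta,v}$ back to $f*f_{g\zeta,v}$.

Now perform surgery on the $r$ belt circles $w_j\subset\Sigma_r\times\{\mathrm{pt}\}$, framed by the tori $w_j\times a$. The marking kills these circles. Each surgery replaces a collar $w_j\times I\times a$ by the connected sum of two solid tori with meridian $w_j$. In other words it compresses the $j$-th handle of $\Sigma_r$ and adds a summand $S^1\times S^2$. The result is $X\#Y_0\#^r(S^1\times S^2)$.

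The group $\pi_1(X\#Y_0)$ is generated by $\pi_1X$, $\pi_1C$ and $z$, which the surgeries do not touch. So the new marking restricts to $f*f_{g\zeta}$ there. By 2.6, another $r$ handles remove the summands $S^1\times S^2$. ∎

The number of handles in c) does not depend on $g$. This is how arbitrarily large solutions of a Diophantine equation will be accommodated by a fixed number of surgeries.

**The manifolds of Theorem 4.1.** Take the data of 4.2. Put $\Lambda=\Lambda_0\oplus\mathbf Zu$, and let $n$ be its rank. Let $F$ be free on $u$ and a basis of $\Lambda_0$. Let $B=\#^nS^1\times S^2$, so that $\pi_1B=F$ and $H_1(B)=\Lambda$. For each $c\in I$ choose $\xi_c\in F$ with homology class $u+x_c$.

Choose $v_c=(v_{c,1},\dots,v_{c,r})$ in $F$ whose images generate the full preimage of $V_c$ in $\Gamma=F/F_k$. For this take lifts of a basis of $V_c$, together with all left-normed commutators of weights $2,\dots,k-1$ in the generators of $F$. Pad each list with $1$'s, so that $r$ is independent of $c$ and $s$.

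Choose distinct odd primes $\ell_c$, with product $\ell$, and a prime $p\equiv1\pmod{2\ell}$. Choose $\omega_c\in\mathbf F_p^\times$ of order $2\ell_c$. Then
$$\omega_c^{\,\ell}=-1,\qquad\text{and $\omega_{c'}^{\pm1}$ is not a power of $\omega_c$ if $c'\ne c$.}\tag{1}$$
Choose an integer $m_c\ge1$ congruent to $\omega_c/(1-\omega_c)$ modulo $p$, so that $(m_c+1)\omega_c=m_c$ in $\mathbf F_p$. Let $Y_0^c$ and $Y_r^c$ be the building blocks with $m=m_c$. In characteristic $p$ the roots of their Alexander polynomial are $\omega_c^{\pm1}$.

Let $X$ be the connected sum of $B$ with $N$ copies of $Y_0^c$ for each $c\in I$. Let $L\subset X$ be any framed link with one component for each of these summands, representing $z\xi_c^{-1}$. Put
$$M_N=X_L.$$
This manifold does not depend on $s$.

Let $X'$ be the connected sum of $B$ with $N$ copies of $Y_r^c$ for each $c\in I$. Apply 2.3 to $X'$ with $t=u^\ell$. For the $g_i$ take, from each summand $Y_r^c$, the elements
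$$zu^{-1},\qquad y_jv_{c,j}^{-1},\qquad w_j\qquad(1\le j\le r).$$
This gives a framed link $L'$ with $e=(2r+1)|I|N$ components. Put
$$M'_{N,s}=X'_{L'},\qquad \rho=(4r+2)|I|,$$
so that $\rho N=2e$. Only the words $v_{c,j}$ depend on $s$, and the construction is effective.

In both cases the link components represent part of a basis of the free abelian group $H_1$. By duality their meridians are null-homologous in the exterior, so surgery simply divides $H_1$ by their classes. We may therefore identify
$$H_1(M_N)=\Lambda=H_1(M'_{N,s}).$$

**Proof of 4.1 a).** Map $\pi_1X$ onto $F$ by the identity on $\pi_1B$ and by $f_{\xi_c}$ on the summands. Map $\pi_1X'$ onto $F$ by the identity and the $f_{u,v_c}$. These maps kill $L$ and $L'$. So the groups of $M_N$ and $M'_{N,s}$ map onto $F$. As in the proof of 2.5, these maps induce isomorphisms $\pi_1/(\pi_1)_k\cong\Gamma$. The fundamental classes have image zero in $H_3(\Gamma)$, because $H_3(F)=0$. The same is true of $B$.

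By [CGO, 6.1 and 2.3], two manifolds lie at finite $d_k^{\pm}$-distance if some isomorphism between their quotients $\pi_1/(\pi_1)_k$ matches the images of their fundamental classes in $H_3$. ∎

**Proof of 4.1 b).** Let $A$ be as in 4.2, and let $\Phi$ be an automorphism of $F$ inducing $A\oplus1$ on $\Lambda$. The element $\Phi(\xi_c)u^{-1}$ has homology class $Ax_c\in V_c$. Hence in $\Gamma$ we have
$$\Phi(\xi_c)=g_c\,u\quad\text{for some }g_c\in\langle v_{c,1},\dots,v_{c,r}\rangle.$$
Let $\pi:F\to\Gamma$ be the projection. We pass from $M'_{N,s}$ to $M_N$ in four steps.

1. Mark $X'$ by $\pi$ and the $f_{u,v_c}$. This marking kills $L'$. So $M'_{N,s}$, suitably marked, is joined to $X'$ by $(2r+1)|I|N$ handles.
2. Apply 4.3 c), with $g=g_c$, to each summand in turn. After $2r|I|N$ handles we reach $X$, marked by $\pi$ and the $f_{\Phi(\xi_c)}$.
3. Apply a diffeomorphism of the summand $B$ inducing $\Phi$. Now $X$ is marked by $\pi\circ\Phi$ and the $f_{\Phi(\xi_c)}$.
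4. This marking kills every $z\xi_c^{-1}$. So $|I|N$ handles, attached along $L$, lead to $M_N$.

The total is $(4r+2)|I|N=\rho N$. The bound on $d_k^{\pm}$ follows from 2.5. ∎

**Proof of 4.1 c).** We begin with two estimates, for characters of $\Lambda$ in characteristic $p$.

First suppose that $\chi_0(u+x_c)\ne\omega_c^{\pm1}$ for every $c$. Regarded as a character of $X$, $\chi_0$ sends the loop $z$ of a summand $Y_0^c$ to $\chi_0(u+x_c)$. So $\nu(X,\chi_0)=n+|I|N$ by 4.3 a). There are cocycles which vanish on $F$ and take arbitrary values on the loops $z$, hence on the components of $L$. The same holds for $\chi_0^{-1}$. By 2.2,
$$\nu(M_N,\chi_0)=n.\tag{2}$$

Next suppose that $\chi(u)=\omega_c$ and $\chi(V_c)=1$ for some $c$. Regarded as a character of $X'$, $\chi$ sends every $z$ to $\omega_c$ and every $w_j$ to $1$. On the $N$ summands $Y_r^c$ it also sends every $y_j$ to $1$. So $\nu(X',\chi)\ge n+e+N$ by 4.3 b). By (1) we have $\chi(t)=-1$, and 2.3 gives
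$$\nu(M'_{N,s},\chi)\ge n+2e+N=n+(\rho+1)N.\tag{3}$$

Now let $s\notin S$, and let $\phi$ be any isomorphism from $H(M_N\#P)$ to $H(M'_{N,s}\#P)$. Both groups are $\Lambda\oplus H(P)$. Put $U_c=V_c\oplus\mathbf Zu$, which is a direct summand.

We claim that $\phi(u+x_c)\notin U_c$ for some $c$. Suppose not. The vectors $u+x_c$ span $\Lambda$, so $\phi(\Lambda)\subset\Lambda$. Equality holds, because $\phi(\Lambda)$ is a direct summand of the same rank. The pair $(0,0)$ gives $\phi(u)=\pm u$. Then $\phi$ induces an automorphism $A$ of $\Lambda/\mathbf Zu=\Lambda_0$ with $Ax_c\in V_c$ for all $c$. This contradicts 4.2.

Fix such a $c$. Define a character $\chi$ of $\Lambda\oplus H(P)$, with values in a rational function field over $\mathbf F_p$, as follows. Let $\chi(V_c)=1$ and $\chi(u)=\omega_c$, and send a basis of a complement of $U_c$ to independent indeterminates. The values of $\chi$ on $U_c$ are powers of $\omega_c$, and its other values are transcendental.

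Put $\chi_0=\chi\circ\phi$. Then $\chi_0(u+x_c)$ is transcendental. For $c'\ne c$, the value $\chi_0(u+x_{c'})$ is transcendental or a power of $\omega_c$, so by (1) it is not $\omega_{c'}^{\pm1}$. Thus (2) applies to $\chi_0|_\Lambda$ and (3) applies to $\chi|_\Lambda$. Since $0\le\nu(P,\cdot)\le\operatorname{rank}\pi_1P$,
$$\nu(M'_{N,s}\#P,\chi)-\nu(M_N\#P,\chi\circ\phi)\ge(\rho+1)N-\operatorname{rank}\pi_1P.$$
As $\phi$ was arbitrary, the proof of Theorem 4.1 is complete. ∎

The gap between b) and c) leaves room to make the manifolds hyperbolic.

**Proposition 4.4.** *For $S$, $k$ and $n$ as in 4.1 there are an integer $R$, a hyperbolic manifold $M$, and a computable sequence of hyperbolic manifolds $M(s)$, all $k$-surgery equivalent to $\#^nS^1\times S^2$, with the following properties. If $s\in S$, then $M$ and $M(s)$ have markings joined by $R-2$ handles, so $d_k^{\pm}(M,M(s))\le R$. If $s\notin S$, then $D(M,M(s))>R$.*

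**Proof of 4.4.** Every manifold contains a null-homotopic knot with hyperbolic complement [My], and $1/q$ surgery on that knot is hyperbolic for large $q$ [Th]. Such a surgery can be found effectively. One enumerates knots, null-homotopies and integers $q$, and tests each result for hyperbolicity, which is decidable (see [AFW]). Obtain $M$ and $M(s)$ in this way from $M_9$ and $M'_{9,s}$. Put $R=9\rho+6$.

These surgeries preserve $H_1$ and the $k$-surgery equivalence class [CGO, 2.3]. Each is equivalent to integral surgery on two null-homotopic curves, the knot and its meridian, so any marking extends across two handles. If $s\in S$ we therefore have markings joined by $9\rho+4$ handles, and 2.5 applies. If $s\notin S$, then 4.1 c) with $P=S^3$ and 2.1 give $D(M,M(s))\ge9(\rho+1)-2=R+1$. ∎

**Proof of 3.1.** Use 4.4 with $k=2$. By 2.5, A implies B and D. Clearly B implies C. Either C or D gives $D(M,M(s))\le R$ by 2.1, and hence A.

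Composing a gluing map with a Dehn twist is surgery on the twisting curve, with framing $\pm1$ relative to the Heegaard surface [Li]. A separating curve bounds in that surface. So E implies B.

Finally assume A, and take the $R$-component link supplied by 2.5. The proof of [CGO, 3.17] alters its components one at a time to give a $\pm1$-framed boundary link with the same surgery and the same number of components. Thicken a system of disjoint Seifert surfaces for it, and add 1-handles along one side until the result is half of a Heegaard splitting of $M$. The Seifert surfaces then lie in the Heegaard surface. The components are separating curves there, and the surgeries are Dehn twists along them. This is E. ∎

## §5. Rational Homology Surgery Distance

The surgeries counted by $d^{\mathbf Q}$ are the non-longitudinal surgeries on rationally null-homologous knots, which generate the rational homology surgery equivalence of [CGO, §5]. They have another description. Thurston's *big Dehn surgery graph* [HW] has a vertex for each manifold, which we take to be oriented, and an edge whenever one surgery joins two manifolds. Then $d^{\mathbf Q}$ is the path metric of the full subgraph on the manifolds with a given first Betti number.

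**Theorem 5.1.** *For every sufficiently large $b$, the path metric on the manifolds with $\beta_1=b$ is not computable, even within the component of $\#^bS^1\times S^2$. Moreover the condition $d^{\mathbf Q}(M,M(s))\le R$ may be added to the equivalent conditions of Theorem 3.1.*

**Proof of 5.1.** The second statement holds because $D\le d^{\mathbf Q}\le d$. For the first, apply 4.1 with $k=2$ and a non-recursive $S$. Given $b\ge n$, take $P=\#^{\,b-n}S^1\times S^2$ and $N=b-n+3$. A sequence of surgeries persists after connected sum with $P$. So $d^{\mathbf Q}(M_N\#P,\ M'_{N,s}\#P)$ is at most $\rho N+2$ if $s\in S$, and at least $\rho N+3$ otherwise. ∎

## §6. Distances Preserving Lower Central Series Quotients

Let $d_k$ count $1/q$ surgeries on knots in the $k$-th term of the lower central series. Let $d_k^{\mathbf Q}$ count non-longitudinal surgeries on knots in the $k$-th term of the rational lower central series. These are the metrics on the $k$-surgery and rational $k$-surgery equivalence classes of [CGO, §6]. They satisfy
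$$D\le d^{\mathbf Q}\le d_k^{\mathbf Q}\le d_k\le d_k^{\pm}.$$
Theorem 4.1 bounds the last of these from above and the first from below, so it applies to all of them at once.

**Theorem 6.1.** *For each $k\ge2$ there is an integer $n$ with the following property. For every manifold $P$, none of $d_k^{\mathbf Q}$, $d_k$ and $d_k^{\pm}$ is computable on the $k$-surgery equivalence class of $P\#^n(S^1\times S^2)$. Each has a ball in that class with undecidable membership problem. If $P=S^3$, this remains so when the center of the ball and the manifolds to be tested are required to be hyperbolic.*

**Proof of 6.1.** Apply 4.1 with a non-recursive $S$ and $N=\operatorname{rank}\pi_1P+3$. Connected sum with $P$ preserves sequences of $\pm1$ surgeries on knots in $(\pi_1)_k$. So $M_N\#P$ and $M'_{N,s}\#P$ lie in the stated class. Each of the three distances between them is at most $\rho N+2$ if $s\in S$, and at least $\rho N+3$ if $s\notin S$. The last statement follows from 4.4. ∎

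**Remark 6.2:** Two cases are not reached by this method. For homology spheres there is no isomorphism $\phi$ to choose, so we learn nothing about computing the Dehn surgery number studied in [Au] and [DLM]. Nor do we decide whether distance in the whole of Thurston's graph is computable. If markings are ignored, the four steps in the proof of 4.1 b) join $M_N$ to $M'_{N,s}$ by $\rho N$ surgeries for every $s$. What is undecidable is whether about that many surgeries suffice when homology must be preserved.
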